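\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\title{The number of minimal disks bounded by a smooth curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

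\begin{abstract}
We construct a $C^\infty$ Jordan curve in $\R^3$ that bounds infinitely many
immersed, strictly stable minimal disks. Its total curvature can be taken
arbitrarily close to $4\pi$. Each disk contains a small copy of half of
Enneper's surface, a relative of the double hairpin solution of the one-phase
free boundary problem. We control
this piece in a conformal coordinate in which its size is a regular parameter.
We also show that disks of least area bounded by a $C^\infty$ Jordan curve in
$\R^3$ have no boundary branch points, so that there are only finitely many of
those.
\end{abstract}

\maketitle

\section{Introduction.}

Plateau's problem for a Jordan curve $\Gamma\subset\R^3$ asks for a continuous
map $X$ from the closed unit disk $\overline B$ to $\R^3$ such that
\begin{equation}\label{plateau}
\begin{array}{ll}
\Delta X=0 & \text{in } B,\\
|X_x|=|X_y|,\quad X_x\cdot X_y=0 & \text{in } B,\\
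X:\del B\to\Gamma & \text{is a homeomorphism.}
\end{array}
\end{equation}
The solutions, called \emph{minimal disks}, are critical points of the area
\[
\operatorname{Area}(X)=\int_B|X_x\times X_y|\,dx\,dy .
\]
Douglas and Rad\'o found a \emph{disk of least area}, that is, a solution that
minimizes area among all maps in $C(\overline B)\cap W^{1,2}(B)$ whose boundary
values parametrize $\Gamma$ monotonically. Such a disk is immersed in the
interior \cite{Os,Gu73,Alt}. If $\Gamma$ is real-analytic, it is immersed up to
the boundary \cite{GL}, and there are only finitely many disks of least area
\cite{To}.

The \emph{finiteness problem} asks whether a smooth Jordan curve in $\R^3$ can
bound infinitely many minimal disks, or infinitely many stable ones (see
\cite{Cou,Ni89,Yau,DHS}). There is exactly one disk when the total curvature of
$\Gamma$ is less than $4\pi$ (\cite{Ni73}, \cite[Chapter 5]{DHS}), and there
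are finitely many for a generic curve \cite{BT}. B\"ohme \cite{Bo} found curves
of total curvature close to $4\pi$ with an arbitrarily large number of branched
solutions. Infinitely many solutions are known for curves with a singular point
\cite{Cou,Wh94}, for a smooth curve in $\R^4$ \cite{Mo76}, and, with other
topological types, for boundaries with several components \cite{Mo81}. To our
knowledge, the case of one smooth curve in $\R^3$ has remained open, even for
disks of least area.

Our approach has a parallel in the work of Jerison and Kamburov \cite{JK} on
non-minimizing solutions of the planar one-phase free boundary problem. Where
the free boundary is sharply curved, they identify the solution with the double
hairpin of \cite{HHP} by a conformal map. The size of the hairpin is the value
of the solution at one distinguished point, and the estimates for the conformal
map hold up to unit scale, uniformly as that size tends to zero. Traizet's
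correspondence \cite{Tra} then carries the result over to minimal surfaces. A
similar uniformity holds in our construction.

The model we need is best described in the Weierstrass representation
\begin{equation}\label{weier}
X[f,g,P](w)=P+\Big(\int_0^w f^2+\overline{\int_0^w g^2},\ \ 2\Im\int_0^w fg\Big)
\in\C\times\R=\R^3 ,
\end{equation}
where $f$ and $g$ are holomorphic. If $f$ and $g$ are real on an interval
around $0$, then $X$ maps the interval into a straight line. The same data give
a local solution of the one-phase problem. Indeed, if $\zeta'=(f-ig)^2\ne0$,
then $\Im\int_0^w(f^2+g^2)$ is a harmonic function of $\zeta$ that vanishes and
has unit gradient on the image of the interval. Traizet's surface for this
solution is the conjugate of $X$. On the upper half-plane, the data
\[
(f,g)=\frac{(w,\,-1)}{1-w^2}\qquad\text{and}\qquad (f,g)=(w,\,-b),\quad b>0,
\]
give the double hairpin and half of Enneper's surface, respectively. The second
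model does not occur in \cite{JK} because its $\zeta$ is not injective. As a
minimal surface bounded by a line, it was studied by White \cite{Wh96}. When
$b\to0$ its curvature blows up and it converges to the boundary branch point
$w\mapsto w^3/3$, while $(f,g)$ remains perfectly regular.

Our first theorem answers the finiteness problem.

\begin{theorem}\label{thm:infinite}
For every $\eps_0>0$ there is a $C^\infty$ Jordan curve $\Gamma\subset\R^3$, of
total curvature less than $4\pi+\eps_0$, that bounds minimal disks
$X_1,X_2,\dots$ with the following properties.
\begin{enumerate}[(a)]
\item Each $X_j$ is an immersion of the closed disk and is strictly stable.
\item The Gauss curvatures satisfy $\max|K_j|\to\infty$. In particular,
infinitely many of the disks are pairwise non-isometric.
\item The $X_j$ converge in $C^3$ to a minimal disk with exactly one branch
point, which lies on the boundary.
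\end{enumerate}
\end{theorem}

The constant $4\pi$ is sharp by the uniqueness theorem quoted above. Like
B\"ohme's curves, ours is a perturbation of a plane curve that bounds a family
of branched disks. At the branch point of the limit in (c), two sheets agree to
infinite order, as they do in an example of Gulliver \cite{Gu91}.

Branch points of this kind are also the obstacle to boundary regularity for
disks of least area. The methods of \cite{GL,Wh97,Wie,Tro} use either
analyticity or a nonvanishing term in a Taylor expansion, and the question of
whether a disk of least area with $C^\infty$ boundary can be branched there is
an old one (see \cite{Gu91,Wh97,DHT}). The theorem of Hardt and Simon \cite{HS}
answers the analogous question when the genus is unrestricted. Our second
theorem answers it for disks.

\begin{theorem}\label{thm:branch}
A disk of least area bounded by a $C^\infty$ Jordan curve in $\R^3$ is an
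immersion of the closed disk.
\end{theorem}

The proof is independent of that of Theorem \ref{thm:infinite}. It combines the
cut-and-paste argument of \cite{Os,GL} with a blow-up at points chosen as in
Wiman--Valiron theory \cite{Hay}.

Tomi proved that a smooth Jordan curve in $\R^3$, all of whose disks of least
area are immersed up to the boundary, bounds only finitely many of them, up to
reparametrization (\cite{To}, see \cite[Section 5.7]{DHS}). Thus stability
cannot be replaced by least area in Theorem \ref{thm:infinite}.

\begin{corollary}
A $C^\infty$ Jordan curve in $\R^3$ bounds only finitely many disks of least
area.
\end{corollary}

We do not decide whether a real-analytic curve can bound infinitely many
minimal disks, or whether a smooth curve can bound infinitely many embedded
ones.

\subsection{Outline of the paper.}
Section \ref{sec:prelim} introduces a family of curves $\gamma_G$, each of
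which bounds an explicit disk with Gauss map $G$ and a boundary branch point.
In Section \ref{sec:reduction} we show that the zeros of a single real function
$a\mapsto c(a,G)$ give minimal disks bounded by $\gamma_G$. The parameter $a$
is the position of the Enneper piece along the curve. In Section
\ref{sec:creation} we compute $c$ to leading order and produce one zero, with a
strictly stable disk, by a small change of $G$. The branch point survives this
change, so the step can be repeated, and this is done in Section
\ref{sec:curve}. Section \ref{sec:least} contains the proof of Theorem
\ref{thm:branch}.

\section{Notation.}

We identify $\R^3$ with $\C\times\R$ and write $e_1$ for the first coordinate
vector. The open disk of radius $r$ about $0\in\C$ is $B_r$. Smooth means
$C^\infty$, and smooth curves have regular parametrizations. The notation
$G=O(w^m)$ refers to $w\to0$. A function is \emph{flat} at a point if it
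vanishes there to infinite order. A function of $t\in\R$ is
\emph{antiperiodic} if it changes sign under $t\mapsto t+L$, where $L$ is the
length defined below.

\section{Preliminaries.}\label{sec:prelim}

The derivative of the map \eqref{weier} in the unit direction $\tau\in\C$ is
\begin{equation}\label{deriv}
\big(f^2\tau+\overline{g^2\tau},\ 2\Im(fg\tau)\big),
\end{equation}
a vector of length $|f|^2+|g|^2$. So $X$ is conformal and harmonic, and its
branch points are the common zeros of $f$ and $g$. With $N=g/f$, the unit
normal and the Gauss curvature are
\begin{equation}\label{normal}
\frac{(-2\Im N,\,-2\Re N,\,1-|N|^2)}{1+|N|^2},\qquad
K=-\frac{4|fg'-gf'|^2}{(|f|^2+|g|^2)^4}.
\end{equation}
The components of the normal solve the Jacobi equation $\Delta J+VJ=0$, where
$V=-2K(|f|^2+|g|^2)^2$. An immersion $X$ of a closed domain $\overline D$ is
\emph{strictly stable} if
\[
\mathcal Q(\eta):=\int_D|\nabla\eta|^2-V\eta^2>0
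\quad\text{for all nonzero }\eta\in H^1_0(D).
\]
Being a strictly stable immersion is an open condition on
$(f,g)\in C^1(\overline D)$.

Fix a smooth, bounded, convex domain $D$ in the upper half-plane with three
properties. It is symmetric under $w\mapsto-\bar w$. Its boundary contains an
interval of the real axis around $0$. Finally, $|w|$ increases strictly along
each half of $\del D$, from $0$ to the top. A round disk that has been slightly
flattened at the bottom will do. We use $D$ in place of $B$ as the parameter
domain.

Let $w(t)$ be the counterclockwise arclength parametrization of $\del D$, of
period $L$, with $w(t)=t$ near $0$, and let $\tau=w'(t)$. Write
$w=Ae^{i\chi}$, where $A$ and $\chi$ are smooth and real, $\chi=0$ near $t=0$,
$A$ is antiperiodic, and $\chi(t+L)=\chi(t)+\pi$. Set
\[
\theta_0=\arg\tau+2\chi,\qquad \sigma(t)=\int_0^tA^2,\qquad
\gamma_0(\sigma(t))=\big(w(t)^3/3,\,0\big).
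\]
Then $\gamma_0$ is a smooth closed plane curve with arclength $\sigma$ and unit
tangent $e^{i\theta_0}$, and $\gamma_0(\sigma)=\sigma e_1$ near $\sigma=0$. By
convexity, $\arg\tau$ and $\chi$ are nondecreasing. Hence $\gamma_0$ has total
curvature $4\pi$.

Let $\cG$ be the Banach space of functions $G\in C^{21}(\overline D)$ that are
holomorphic in $D$ and whose derivatives of orders $0,\dots,21$ vanish at $0$.
For $G\in\cG$ put
\[
X_G=X[w,wG,0],\qquad \gamma_G(\sigma(t))=X_G(w(t)).
\]
The disk $X_G$ has exactly one branch point, at $w=0$. We call $G\in\cG$
\emph{admissible} if it is smooth on $\overline D$ and real on some interval
around $0$. In that case $G$ extends holomorphically across $0$ by reflection,
and $\gamma_G$ runs along the $e_1$-axis near $\sigma=0$.

\begin{lemma}\label{lem:curves}
\begin{enumerate}[(a)]
\item The map $G\mapsto\gamma_G$ is continuous from $\cG$ to $C^7$, and
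$\gamma_G(0)=0$, $\gamma_G'(0)=e_1$.
\item If $G$ is smooth on $\overline D$ and flat at $0$, then
$\gamma_G\in C^\infty$.
\item If $G=\delta w^{23}$ with $\delta>0$ small, then $\gamma_G$ is embedded.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $t=0$ we have $d/d\sigma=t^{-2}d/dt$. So the $j$-th derivative in $\sigma$
of a function $v(t)$ is a combination of the terms $t^{i-3j}v^{(i)}(t)$,
$i\le j$. If $v\in C^{3j}$ has vanishing $3j$-jet at $0$, these terms are
bounded by $C\|v\|_{C^{3j}}$ and tend to zero with $t$. Applying this to
$v=X_G(w(t))-X_0(w(t))$ gives (a) and (b).

Two distinct points of $\del D$ with the same cube have the same modulus, so
they are mirror images. Hence $\gamma_0$ has exactly one double point, which
comes from the points $w_\pm\in\del D$ with arguments $\pi/6$ and $5\pi/6$. As
$\delta\to0$, the curves in (c) converge in $C^1$ to the immersion $\gamma_0$.
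The parameters of any double points must therefore converge to $w_+$ and $w_-$.
But the third coordinate of $X_G$ is $\delta\Im(w^{26})/13$, and
$\Im w_+^{26}=-\Im w_-^{26}\neq0$.
\end{proof}

The next lemma raises the order of vanishing of $G$ at a small cost. It is a
holomorphic form of the cutoff used in Borel's lemma.

\begin{lemma}\label{lem:cutoff}
Let $G$ be admissible and $G=O(w^{m+1})$, $m\geq21$. For every $M$, the
function $G$ is a limit in $C^m(\overline D)$ of admissible functions that are
$O(w^M)$.
\end{lemma}

\begin{proof}
Choose a real $\mu\in C_c^\infty((1,2))$ such that
$\Lambda(w)=\int\mu(x)(x-w)^{-1}dx$ satisfies $\Lambda(0)=1$. This function is
smooth on the closed upper half-plane, real on $(-1,1)$, and
$|\Lambda^{(j)}(w)|\le C_j(1+|w|)^{-1-j}$. For $\rho>0$ the function
$G(w)(1-\Lambda(w/\rho))$ is admissible and is $O(w^{m+2})$. If $i+j\le m$,
then on $D$
\[
|G^{(i)}(w)|\,\rho^{-j}|\Lambda^{(j)}(w/\rho)|
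\le C|w|^{m+1-i}\rho\,(\rho+|w|)^{-1-j}\le C\rho .
\]
So this function tends to $G$ in $C^m$ as $\rho\to0$. Now repeat the step
finitely many times.
\end{proof}

\section{Reduction to one equation.}\label{sec:reduction}

We first write the boundary condition in a form that does not degenerate at a
branch point. Let $\gamma$ be a closed curve that is $C^7$-close to $\gamma_0$,
and fix a small $s_0>0$. For $t\in\R$ and $Y\in\R^3$ close to
$\gamma_0(\sigma(t))$, let $\gamma(s)$ be the point nearest to $Y$ on the arc
$|s-\sigma(t)|\le s_0$. Set $\mathbf n=Y-\gamma(s)$, and define a unit vector
$T$ and small angles $\vartheta,\beta$ by
\begin{equation}\label{T}
T=\frac{\gamma'(s)/|\gamma'(s)|-\mathbf n}{\sqrt{1+|\mathbf n|^2}}
=\big(e^{i(\theta_0(t)+\vartheta)}\cos\beta,\ \sin\beta\big).
\end{equation}
The angles are $C^6$ functions of $(t,Y)$, periodic in $t$, and they depend
continuously on $\gamma$. For $f,g\in\C$ put
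\begin{gather*}
\hat f=fe^{-i\chi-i\vartheta/2},\qquad \hat g=g\,\tau e^{i\chi+i\vartheta/2},\\
\Psi_\gamma(t,Y,f,g)=\Big(\Im\hat f-\tan\tfrac\beta2\,\Re\hat g,\ \
\Im\hat g-\tan\tfrac\beta2\,\Re\hat f\Big).
\end{gather*}
The function $\Psi_\gamma$ is real-linear in $(f,g)$ and antiperiodic in $t$.
For $t$ near $0$, at points where $T=e_1$, it equals $(\Im f,\Im g)$.

\begin{lemma}\label{lem:boundary}
We have $\Psi_\gamma(t,Y,f,g)=0$ if and only if the vector \eqref{deriv} is a
nonnegative multiple of $T$. Suppose that $X=X[f,g,P]$ is close to $X_0$ and
that $\Psi_\gamma(t,X,f,g)=0$ on all of $\del D$. Then
$X(w(t))=\gamma(s(t))$, where $s-\sigma$ is periodic and
$|\gamma'(s)|\,s'=|f|^2+|g|^2$.
\end{lemma}

\begin{proof}
Call the vector \eqref{deriv} $X_t$. It equals
$\big(e^{i(\theta_0+\vartheta)}(\hat f^2+\overline{\hat g^2}),\,
2\Im(\hat f\hat g)\big)$. Separating real and imaginary parts, we find
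\[
|X_t|-X_t\cdot T
=|\hat f|^2+|\hat g|^2-\cos\beta\,\Re(\hat f^2+\hat g^2)
-2\sin\beta\,\Im(\hat f\hat g)
=2\cos^2\tfrac\beta2\,|\Psi_\gamma|^2 ,
\]
which gives the first statement. If $\Psi_\gamma$ vanishes along $\del D$, then
\[
\frac{d}{dt}|\mathbf n|^2=2\,\mathbf n\cdot X_t
=-\frac{2|X_t||\mathbf n|^2}{\sqrt{1+|\mathbf n|^2}} .
\]
Since $\mathbf n$ is periodic and $X_t\not\equiv0$, this forces
$\mathbf n\equiv0$. The remaining assertions follow.
\end{proof}

The linearized problem has a one-dimensional obstruction, which corresponds to
a simple pole of $g$ at $0$. Adding $c/w$ to the data $g=wG$ changes $X_G$, to
first order in $c$, by $cY_G$, where
\[
Y_G(w)=\Big(2\,\overline{\int_0^wG},\ \ 2\Im w\Big).
\]
The corresponding first-order change in $\Psi_{\gamma_G}$ is $cR_G$, where
\begin{equation}\label{R}
R_G(t)=\Psi_{\gamma_G}(t,X_G,0,1/w)
+\del_Y\Psi_{\gamma_G}(t,X_G,w,wG)\,Y_G,\qquad w=w(t).
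\end{equation}
Near $t=0$ the first term is $t^{-1}\Psi_{\gamma_G}(t,X_G,0,1)$, and the
numerator vanishes at $t=0$ by Lemma \ref{lem:curves}(a). Hence $R_G$ belongs
to $C^5$ and depends continuously on $G$ near $0\in\cG$. If $G$ is admissible,
then $R_G$ vanishes on any interval of $\del D\cap\R$ around $0$ on which $G$
is real, because $Y_G$ is parallel to $e_1$ there.

Let $\cH$ be the space of holomorphic functions in $C^{2,1/2}(\overline D)$,
with a norm that dominates the suprema of a function and of its derivative. Let
$\cY$ be the space of antiperiodic maps in $C^{2,1/2}(\R;\R^2)$. Products carry
the maximum norm. For $Z=(f,g,P,c)\in\cH\times\cH\times\R^3\times\R$ near
$Z_0=(w,0,0,0)$, define
\[
\cF_{a,G}(Z)=\Big(\Psi_{\gamma_G}(t,X[f,g,P],f,g)+cR_0,\ \
3P_1-a,\ \ \Re f(0),\ \ \Re f'(0)-1,\ \ \Re f''(0)\Big).
\]
This is a $C^1$ map into $\cY\times\R^4$. The map and its derivative depend
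continuously on $(a,G)\in\R\times\cG$ near $(0,0)$. The last three components
fix the conformal parametrization.

\begin{lemma}\label{lem:linear}
The derivative $\cL$ of $\cF_{0,0}$ at $Z_0$ is invertible.
\end{lemma}

\begin{proof}
Let $(\dot f,\dot g,\dot P,\dot c)$ be a variation of $Z$. The variation of $X$
is $(F,u)$, where
\[
F=\dot P_1+i\dot P_2+2\int_0^ww\dot f,\qquad
u=\dot P_3+2\Im\int_0^ww\dot g .
\]
On $\del D$ write $F=e^{i\theta_0}(\xi+i\nu)$, and let $\kappa$ be the
curvature of $\gamma_0$, so that $\theta_0'=\kappa A^2$. By \eqref{T},
$\dot\vartheta=\kappa\xi-\nu$ and $\dot\beta=-u$. The same formulas give
$R_0=(0,\ A^{-1}\Im\tau+A\Im w)$. The two components of $\cL$ in $\cY$ are
therefore
\[
\cL_1=\Im(\dot fe^{-i\chi})-\tfrac12A(\kappa\xi-\nu),\qquad
\cL_2=\Im(\dot g\,\tau e^{i\chi})+\tfrac12Au
+\dot c\,(A^{-1}\Im\tau+A\Im w).
\]

If a smooth phase $\phi$ increases by $m\pi$ around $\del D$, then the
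Riemann--Hilbert operator $h\mapsto\Im(he^{-i\phi})$ on $\cH$ is Fredholm of
real index $m+1$. (Map $D$ to the unit disk, multiply by a nonvanishing
holomorphic function to make $\phi$ linear, and use Fourier series.) The
leading terms of $\cL_1$ and $\cL_2$ have $m=1$ and $m=-3$, so their indices
are $2$ and $-2$. The other terms are compact. There are four scalar unknowns
and four scalar equations, so $\cL$ has index zero.

It remains to show that $\cL$ is injective. Differentiating $F$ and $u$ along
$\del D$ gives
\[
\nu'+\kappa A^2\xi=2A\Im(\dot fe^{-i\chi}),\qquad
u'=2A\Im(\dot g\,\tau e^{i\chi}).
\]
Hence, with $v=u+2\dot c\Im w$,
\[
2A\,\cL_1=\nu'+A^2\nu,\qquad 2A\,\cL_2=v'+A^2v .
\]
For an element of the kernel, the periodic functions $\nu$ and $v$ must vanish.
Since $v$ is harmonic, it vanishes in $D$, so $w\dot g+\dot c\equiv0$. It
follows that $\dot c=0$, $\dot g=0$ and $\dot P_3=0$.

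Since $\nu=0$, the functions $F$ and $\dot f$ are real on the real axis near
$0$. The four scalar equations now give $F=O(w^5)$. Thus $F/w^2$ is a
holomorphic vector field on $D$, tangent to $\del D$, with a zero of order at
least three at $0$. On the unit disk, a holomorphic field tangent to the
boundary is a polynomial of degree at most two. So $F\equiv0$.
\end{proof}

\begin{prop}\label{prop:reduction}
There are $a_0,C_0>0$, a closed ball $\cB$ about $Z_0$ of radius at most $1/4$,
and an open ball $\cU$ about $0\in\cG$ such that the following holds for
$|a|<a_0$ and $G\in\cU$.
\begin{enumerate}[(a)]
\item The map $\cF_{a,G}$ has a unique zero $Z(a,G)$ in $\cB$, and it depends
continuously on $(a,G)$. Moreover, $Z(0,G)=(w,wG,0,0)$ is an interior point of
$\cB$.
\item $\|Z-Z(a,G)\|\le C_0\|\cF_{a,G}(Z)\|$ for all $Z\in\cB$, and
$C_0\|R_G-R_0\|_{\cY}\le\frac12$.
\item Let $c(a,G)$ be the last component of $Z(a,G)$, and let $X_{a,G}$ be the
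map \eqref{weier} given by the other three. If $c(a,G)=0$, then $X_{a,G}$ maps
$\del D$ monotonically once around $\gamma_G$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $C_0=2\|\cL^{-1}\|$. Choose $\cB$ and $\cU$ so that
$\|D\cF_{a,G}-\cL\|\le1/C_0$ on $\cB$. After shrinking $\cU$ and $a_0$, the map
$Z\mapsto Z-\cL^{-1}\cF_{a,G}(Z)$ is a contraction of $\cB$ with constant
$\frac12$. This gives the zero, its continuity and the first inequality in (b).
Lemma \ref{lem:boundary} shows that $\cF_{0,G}(w,wG,0,0)=0$, and it gives (c).
The remaining assertions hold once $\cU$ is small enough.
\end{proof}

\section{Creation of a stable disk.}\label{sec:creation}

The number $g(0)$ measures the size of the Enneper piece of $X_{a,G}$, as the
value at the saddle point measures the hairpin in \cite{JK}. The constants in
Proposition \ref{prop:reduction} do not depend on it. We now exploit this by
comparing $X_{a,G}$ with an explicit surface through a conformal map. Set
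\[
\varphi_a(W)=W(1+aW^{-3})^{1/3},\qquad |W|>|a|^{1/3},
\]
so that $\varphi_a(W)^3=W^3+a$. Composition with $\varphi_a$ moves the branch
point along the $e_1$-axis. Its derivative in $a$ is a local form of the forced
Jacobi fields of \cite{BT}. We have
\begin{equation}\label{binom}
\varphi_a(W)^j=\sum_{i\geq0}\binom{j/3}{i}a^iW^{j-3i},
\end{equation}
and we shall need the coefficients
\[
p_i=\binom{i-2/3}{i}\in(0,1],\qquad q_i=\binom{i-1/3}{i}\in(0,1].
\]

\begin{prop}\label{prop:creation}
Let $G\in\cU$ be admissible, and suppose that for some $n\ge9$ and $\delta>0$
\begin{equation}\label{Gform}
G(w)=\delta\Big(\frac{w^{3n-2}}{p_n}-\frac{w^{3n-1}}{q_n}\Big)+O(w^{3n}).
\end{equation}
Set
\[
G_\eps=G-\delta\eps\,\frac{w^{3n-5}}{p_{n-1}},\qquad
I_\eps=\Big[\eps-\frac{\eps}{2n},\ \eps+\frac{\eps}{2n}\Big].
\]
Then for all small $\eps>0$ the function $c(\cdot,G_\eps)$ has opposite signs
at the endpoints of $I_\eps$. At each of its zeros $a\in I_\eps$, the map
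$X_{a,G_\eps}$ is a strictly stable immersion of $\overline D$ with
$|K(0)|>1/\eps$.
\end{prop}

\begin{proof}
Write $a=\alpha\eps$ and $\lambda=\eps^{1/3}$. All limits are taken as
$\eps\to0$, uniformly for $a\in I_\eps$. Constants may depend on $G$. Fix $r>0$
such that $D\cap B_{3r}$ is a half-disk and $G$ is real on $[-3r,3r]$. By
reflection, $G$ is holomorphic in $B_{3r}$.

\smallskip
\noindent\textbf{Step 1. An approximate solution.}
Away from $0$, the map $\varphi_{-a}=\varphi_a^{-1}$ is close to the identity
and preserves the real axis. So there is a smooth domain $D_a$ that agrees with
$D$ in $B_r$ and with $\varphi_{-a}(D\setminus B_{r/4})$ outside $B_{r/2}$. Let
$\omega:D\to D_a$ be the conformal map normalized by $\omega(w)=w+O(w^3)$.
Since $\del D_a\to\del D$ smoothly, $\omega$ tends to the identity in
$C^\infty(\overline D)$ and, after reflection, on $B_{2r}$.

Because $\varphi_a'=W^2/\varphi_a^2$, the map $X_{G_\eps}\circ\varphi_a$ has
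Weierstrass data $(W,g^*)$, where
\[
g^*(W)=W\,G_\eps(\varphi_a(W)).
\]
This function is defined on $\overline{D_a}\setminus B_{r/2}$ and on the
annulus $2\lambda\le|W|\le2r$. Let $\tilde c$ and $\tilde b$ be the
coefficients of $W^{-1}$ and $W^0$ in its Laurent series, and let $\Pi$ be the
sum of all the negative powers. By \eqref{binom} and \eqref{Gform},
\begin{equation}\label{cb}
\tilde c=\delta\eps^n\alpha^{n-1}(\alpha-1)+O(\eps^{n+1}),\qquad
\tilde b=-\delta\eps^n\alpha^n+O(\eps^{n+1}).
\end{equation}
On $|W|=2\lambda$ we have $g^*=O(\lambda^{3n-1})$. So the coefficient of
$W^{-j}$ is at most $C\lambda^{3n-1}(2\lambda)^j$ in modulus, and
\begin{equation}\label{Pi}
\Pi(W)=\tilde c/W+o(\eps^n)\quad\text{for }|W|\geq r/4 .
\end{equation}
The function $g^\circ=g^*-\Pi$ extends holomorphically to $D_a\cup B_{2r}$ and
is real on $(-2r,2r)$. Define
\[
\tilde f=\omega\sqrt{\omega'},\qquad
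\tilde g=(g^\circ\circ\omega)\sqrt{\omega'},\qquad
\tilde Z=\big(\tilde f,\tilde g,\tfrac a3e_1,\tilde c\big),\qquad
\tilde X=X\big[\tilde f,\tilde g,\tfrac a3e_1\big].
\]
Then $(\tilde f,\tilde g)\to(w,wG)$ smoothly on $\overline D$. Near $0$ this
follows from the maximum principle on $B_r$. Thus $\tilde Z\in\cB$ for small
$\eps$. Since $\tilde f=w+O(w^3)$, the four scalar components of
$\cF_{a,G_\eps}(\tilde Z)$ vanish.

\smallskip
\noindent\textbf{Step 2. The error.}
Write $\Psi$ for $\Psi_{\gamma_{G_\eps}}$. We claim that
\begin{equation}\label{residual}
\Psi(t,\tilde X,\tilde f,\tilde g)=-\tilde c\,R_G+o(\eps^n)
\quad\text{in }\cY .
\end{equation}
For $|t|\le r$ the data $\tilde f,\tilde g$ are real, and $\tilde X$ lies on
the straight part of $\gamma_{G_\eps}$. So the left side and $R_G$ both vanish
there.

On $E=\overline D\setminus B_{2r/3}$, consider the map
$X^\sharp=X_{G_\eps}\circ\varphi_a\circ\omega$. Its data are $\tilde f$ and
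$g^\sharp=(g^*\circ\omega)\sqrt{\omega'}$. It runs along $\gamma_{G_\eps}$ on
$E\cap\del D$, so $\Psi(t,X^\sharp,\tilde f,g^\sharp)=0$ there by Lemma
\ref{lem:boundary}. In view of \eqref{R} and Taylor's formula, the claim will
follow from
\begin{equation}\label{compare}
\tilde g-g^\sharp=-\tilde c/w+o(\eps^n),\qquad
\tilde X-X^\sharp=-\tilde c\,Y_G+o(\eps^n)\qquad\text{in }C^3(E).
\end{equation}
The first relation comes from \eqref{Pi}. It implies
\[
\tilde g^2-(g^\sharp)^2=-2\tilde c\,G+o(\eps^n),\qquad
\tilde f(\tilde g-g^\sharp)=-\tilde c+o(\eps^n),
\]
and these give the second relation up to an additive constant.

To find the constant, evaluate $\tilde X-X^\sharp+\tilde cY_G$ at $w=r$. The
second and third coordinates vanish. The first is $k(\omega(r))+o(\eps^n)$,
where
\[
k(W)=\int_0^W(g^\circ)^2-H(\varphi_a(W))+2\tilde c\int_0^WG,\qquad
H(w)=\int_0^ww^2G_\eps^2 .
\]
On the circle $|W|=\omega(r)$ we have $k'=o(\eps^n)$, by \eqref{Pi}. The mean
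of $k$ on this circle is the constant Laurent coefficient of
$-H\circ\varphi_a$. Computing that coefficient on $|W|=2\lambda$, we see that
it is $O(\lambda^{6n-1})$. Hence $k(\omega(r))=o(\eps^n)$. This proves
\eqref{compare} and \eqref{residual}.

We now know that
$\cF_{a,G_\eps}(\tilde Z)=(\tilde c(R_0-R_G)+o(\eps^n),\,0)$. Proposition
\ref{prop:reduction}(b) yields
\begin{equation}\label{close}
\|Z(a,G_\eps)-\tilde Z\|\le\tfrac12|\tilde c|+o(\eps^n).
\end{equation}
By \eqref{cb}, $c(a,G_\eps)$ is therefore negative at the left endpoint of
$I_\eps$ and positive at the right endpoint.

\smallskip
\noindent\textbf{Step 3. The new disk is immersed.}
Let $a\in I_\eps$ be a zero of $c(\cdot,G_\eps)$, and let $f,g$ be the data of
$X_{a,G_\eps}$. This map sends $[-r,r]$ into the straight part of
$\gamma_{G_\eps}$, so $f$ and $g$ are real there and extend to $B_r$. In
particular, $f(0)=0$ and $f'(0)=1$. Since $D$ is convex and $\cB$ has radius at
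most $1/4$,
\begin{equation}\label{fg}
|f(w)|\ge\tfrac34|w|,\qquad |g(w)-g(0)|\le\tfrac14|w|
\qquad\text{on }\overline D .
\end{equation}
We have $\tilde g(0)=\tilde b$, so \eqref{cb} and \eqref{close} show that
$g(0)<0$ and $g(0)=O(\eps^n)$. Thus $f$ and $g$ have no common zero. By
\eqref{normal}, $|K(0)|=4|g(0)|^{-6}>1/\eps$.

\smallskip
\noindent\textbf{Step 4. The new disk is strictly stable.}
We examine $N=g/f$ at the scale $\lambda$. On each circle $|v|=R\geq2$,
\[
\lambda^{1-3n}g^*(\lambda v)=\delta v\Big(\frac{\varphi_\alpha(v)^{3n-2}}{p_n}
-\frac{\varphi_\alpha(v)^{3n-5}}{p_{n-1}}\Big)+o(1).
\]
The Laurent series in parentheses contains only powers congruent to $1$ modulo
$3$. Let $Q_\alpha$ be its polynomial part. Since $\binom{n-2/3}{n-1}=3np_n$,
\[
Q_\alpha(v)=3\alpha^{n-2}(n\alpha-n+1)\,v+O(v^4),\qquad
n\alpha-n+1\geq\tfrac12 .
\]
Cauchy's formula gives
$\lambda^{1-3n}g^\circ(\lambda v)=\delta vQ_\alpha(v)+o(1)$, locally uniformly
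in $\C$. The same holds for $\tilde g$, and then for $g$, because
$g-\tilde g=O(\lambda^{3n})$ on $B_r$ by \eqref{close}. Also
$\lambda^{-1}f(\lambda v)\to v$. Since $g(0)<0$, we obtain
\begin{equation}\label{Nscale}
N(\lambda v)=\delta\lambda^{3n-2}\Big(-\frac bv+Q_\alpha(v)+e(v)\Big).
\end{equation}
Here $b>0$ and $b\to0$. The function $e$ is holomorphic, real on the real axis,
and tends to zero locally uniformly. Consequently $\Im e(v)/\Im v$ and
$\Im(ve'(v))/\Im v$ also tend to zero locally uniformly.

Fix $v_0>0$ so small that, for $|v|\le v_0$ and $\Im v>0$,
\[
\Im Q_\alpha(v)\geq\tfrac12Q_\alpha'(0)\Im v,\qquad
\Im\big(vQ_\alpha'(v)\big)\ge\tfrac34\Im Q_\alpha(v).
\]
Let $\rho=\lambda v_0$ and $S=D\cap\del B_\rho$, and consider the Jacobi fields
\[
J_1=\frac{2\Im N}{1+|N|^2},\qquad J_3=\frac{1-|N|^2}{1+|N|^2}.
\]
By \eqref{Nscale}, $J_1>0$ in $D\cap\overline{B_\rho}$. By \eqref{fg},
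$|N|\le\frac13+o(1)$ on $\overline D\setminus B_\rho$, so $J_3>0$ there. On $S$
both $N$ and $\rho N'$ tend to zero. Writing $\del_\rho$ for the radial
derivative, we deduce from \eqref{Nscale} that
\[
\rho\,\del_\rho\log J_1\geq\tfrac34-o(1),\qquad
\rho\,\del_\rho\log J_3=o(1)\qquad\text{on }S .
\]
For $\eta\in C_c^\infty(D)$, integration by parts on each side of $S$ gives
\begin{align*}
\mathcal Q(\eta)
&=\int_{D\cap B_\rho}J_1^2\Big|\nabla\frac\eta{J_1}\Big|^2
+\int_{D\setminus B_\rho}J_3^2\Big|\nabla\frac\eta{J_3}\Big|^2
+\int_S\eta^2\,\del_\rho\log\frac{J_1}{J_3}\\
&\geq\int_{D\setminus B_\rho}J_3^2\Big|\nabla\frac\eta{J_3}\Big|^2 .
\end{align*}
The inequality extends to $H^1_0(D)$ by density, so $\mathcal Q\geq0$. Suppose
that $\mathcal Q(\eta)=0$ for some $\eta\neq0$. Then $\eta$ is a first
eigenfunction and has no zeros in $D$. But $\eta/J_3$ is constant on
$D\setminus B_\rho$, and the boundary condition makes this constant zero. This
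contradiction proves strict stability.
\end{proof}

\section{Construction of the curve.}\label{sec:curve}

Let $\cO_0$ be the set of $G\in\cU$ for which $\gamma_G$ is embedded and has
total curvature less than $4\pi+\eps_0$. By Lemma \ref{lem:curves}, it is open
in $\cG$ and contains an admissible function $G_0=\delta_0w^{23}$.

For $j\geq1$, let $\cO_j$ be the set of $G\in\cO_0$ for which there is a
compact interval $I\subset(0,a_0/j)$ such that
\begin{itemize}
\item $c(\cdot,G)$ has opposite signs at the endpoints of $I$, and
\item for each zero $a\in I$ of $c(\cdot,G)$, the map $X_{a,G}$ is a strictly
stable immersion of $\overline D$ with $|K(0)|>j$.
\end{itemize}
The set $\cO_j$ is open in $\cG$. Indeed, $Z(a,G)$ is continuous and $I$ is
compact, so after a small change of $G$ every zero in $I$ is close to one of
the old zeros.

\begin{lemma}\label{lem:dense}
Let $G\in\cO_0$ be admissible with $G=O(w^{m+1})$, $m\geq21$, and let $j\geq1$.
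Then $G$ is a limit in $C^m(\overline D)$ of admissible functions that belong
to $\cO_j$ and are $O(w^{m+2})$.
\end{lemma}

\begin{proof}
Choose $n$ with $3n-5\ge m+2$. By Lemma \ref{lem:cutoff}, an arbitrarily small
change in $C^m$ makes $G=O(w^{3n})$. Adding a polynomial with small real
coefficients, we arrange \eqref{Gform}. For small $\eps$, the function $G_\eps$
of Proposition \ref{prop:creation} then has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Choose a closed ball $\mathcal K_0\subset\cO_0$ of $\cG$ centered at $G_0$.
Using Lemma \ref{lem:dense}, choose inductively admissible functions $G_j$ and
closed balls $\mathcal K_j$ of positive radius centered at $G_j$ such that
\[
G_j=O(w^{22+j}),\qquad
\|G_j-G_{j-1}\|_{C^{20+j}(\overline D)}\le2^{-j},\qquad
\mathcal K_j\subset\mathcal K_{j-1}\cap\cO_j .
\]
The $G_j$ converge in $C^\infty(\overline D)$ to a function $G$ that is flat at
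$0$ and belongs to every $\cO_j$. By Lemma \ref{lem:curves}(b), the image
$\Gamma$ of $\gamma_G$ is a smooth Jordan curve. Its total curvature is less
than $4\pi+\eps_0$.

For each $j$ there is a zero $a_j\in(0,a_0/j)$ of $c(\cdot,G)$ such that
$X_j=X_{a_j,G}$ is a strictly stable immersion with $|K(0)|>j$. By Lemma
\ref{lem:boundary}, $X_j$ maps $\del D$ diffeomorphically onto $\Gamma$. This
proves (a) and (b). Finally, $Z(a_j,G)\to Z(0,G)$, so $X_j\to X_G$ in $C^3$,
which is (c).
\end{proof}

\section{Disks of least area.}\label{sec:least}

We use the following classical facts about a smooth Jordan curve
$\Gamma\subset\R^3$.
\begin{itemize}
\item A minimal disk $X$ bounded by $\Gamma$ is smooth up to the boundary. At a
boundary branch point, $\del X/\del w$ vanishes to finite, even order
(\cite{Hil,Ni69}, \cite[Chapter 2]{DHT}).
\item A disk of least area has no interior branch points \cite{Os,Gu73,Alt}.
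\end{itemize}

Suppose that a disk of least area $X$ has a boundary branch point. Take a
conformal coordinate $w$ on an upper half-disk centered at that point. After a
rigid motion and a dilation,
\[
z:=X^1+iX^2=w^k+O(|w|^{k+1}),\qquad X^3=O(|w|^{k+1}),
\]
with $k\geq3$. The quotient $z/w^k$ is a smooth function of $(|w|,\arg w)$ and
equals $1$ at $|w|=0$. Write $z=re^{i\theta}$, with $\theta$ continuous and
equal to $k\arg w$ at $|w|=0$. Then $(r^{1/k},\theta)$ are smooth coordinates
up to $|w|=0$. So for $\theta$ in any compact subinterval of $(0,k\pi)$ and $r$
small, the surface is a graph $X^3=u(r,\theta)$. The function $u$ is smooth in
$(r^{1/k},\theta)$ up to $r=0$, and $u=O(r^{1+1/k})$.

For $0<\theta<\pi$, consider the two sheets and their difference,
\[
u_1(z)=u(r,\theta),\qquad u_2(z)=u(r,\theta+2\pi),\qquad d=u_2-u_1 .
\]
We always work in a small sector with $\theta$ in a compact subinterval of
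$(0,\pi)$. Let $\mathcal A(p)=\sqrt{1+|p|^2}$. Both sheets solve the minimal
surface equation, so $d$ is real-analytic and
\begin{equation}\label{deq}
\operatorname{div}(M\nabla d)=0,\qquad
M=\int_0^1D^2\mathcal A(\nabla u_1+s\nabla d)\,ds,\qquad
|M-\mathrm{Id}|+r|\nabla M|=O(r^{1/k}).
\end{equation}

We recall the surgery of \cite{GL}. Let $\ell$ be an arc in the sector that
starts at $z=0$ and along which $\theta$ is a smooth function of $r$. It has
two lifts $\ell_1,\ell_2$ to the parameter disk, one on each sheet. They leave
$w=0$ at positive angles to each other and to the real axis. Cut the disk along
both. Along the boundary of the cut disk, the four banks appear in the order
$\ell_1^-,\ell_1^+,\ell_2^-,\ell_2^+$, where the sign records the side of
$\ell$. Glue $\ell_1^+$ to $\ell_2^-$, and then $\ell_1^-$ to $\ell_2^+$,
identifying points with the same value of $z$. Each of these operations closes
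up two adjacent boundary arcs. So the result $B'$ is again a disk,
bi-Lipschitz to $\overline B$, and it has the same boundary as before.

In \cite{GL}, $\ell$ is a curve along which $d=0$. Such a curve need not exist
here \cite{Gu91}. The next lemma measures the cost of using another one.

\begin{lemma}\label{lem:surgery}
Let $v=x+iy$, and let $z(v)$ map the half-strip $\{x>-2,\ |y|<y_0\}$
conformally into the sector. Assume that either $z(v)=z_0e^{-v}$, or else $d$
is flat at $0$ and $z(v)=i(\zeta_0+bv)^{-1/2}$ with $b>0$ and $\Re\zeta_0>2b$.
Express $d$ and $M$ in the coordinate $v$. Then for every smooth $\psi$
supported in $\{|x|<1/2,\ |y|<y_0/2\}$,
\begin{equation}\label{surgery}
\int(\sgn y)\,M\nabla d\cdot\nabla\psi
\le C\int_{-2}^\infty(d^2+d_x^2)(x,0)\,dx+2\int|\nabla\psi|^2 ,
\end{equation}
where $C$ depends only on $y_0$.
\end{lemma}

\begin{proof}
The conformal change of variable conjugates $M$ by a rotation and preserves the
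double integrals in \eqref{surgery}. Let $\ell$ be the image of $[-1,\infty)$.
Take a smooth cutoff $\kappa$ that is supported in
$\{x\ge-3/2,\ |y|\le y_0/2\}$, is independent of $x$ for $x\geq-1$, and equals
$1$ on $[-1,\infty)$. Put
\[
\phi(x,y)=\kappa(x,y)\,d(x,0),\qquad \eta=\tfrac12\phi+\psi\sgn y .
\]
In both cases $\phi$, extended by zero, is a Lipschitz function of $z$. The
function $\eta$ is continuous off $\ell$, and its two traces on $\ell$ satisfy
$\eta^++\eta^-=d$.

Replace $u_1$ by $u_1+\eta$ and $u_2$ by $u_2-\eta$. On $\ell$ we have
$u_1+\eta^\pm=u_2-\eta^\mp$. So the modified surface is a Lipschitz map of $B'$
with the same boundary values as $X$, and its area is at least that of $X$.
Since $D^2\mathcal A\le\mathrm{Id}$, it follows that
\[
0\le\int\big(D\mathcal A(\nabla u_1)-D\mathcal A(\nabla u_2)\big)\cdot\nabla\eta
+\int|\nabla\eta|^2
=-\int M\nabla d\cdot\nabla\eta+\int|\nabla\eta|^2 .
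\]
By \eqref{deq}, $\int M\nabla d\cdot\nabla\phi=0$. Moreover,
$|\nabla\eta|^2\le\frac12|\nabla\phi|^2+2|\nabla\psi|^2$, and
$\int|\nabla\phi|^2$ is bounded by a multiple of the line integral in
\eqref{surgery}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:branch}]
We show that each possible behavior of $d$ at $0$ leads to a contradiction.

\smallskip
\noindent\textbf{Case 1. $d\equiv0$.}
Perform the surgery along a short radial segment. Since the two sheets
coincide, $X$ defines a continuous map on $B'$ with the same area. The
conformal structure of the cut disk extends across the seams, and the map is
conformal and harmonic in the interior of $B'$, except possibly at the two
interior endpoints of the seams. This conformal structure is quasiconformally
equivalent to the standard one on $B$. The measurable Riemann mapping theorem
therefore gives a conformal parametrization by $B$ that extends to a
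homeomorphism of $\overline B$. The two exceptional points are removable,
because the map is continuous. We obtain a disk of least area bounded by
$\Gamma$. Near the tip of the segment it covers the graph of $u_1$ twice, so it
has an interior branch point. This is impossible.

\smallskip
In the other two cases we shall find coordinates as in Lemma
\ref{lem:surgery}, with $y_0$ fixed, and constant multiples $d_j$ of $d$ such
that
\begin{equation}\label{goal}
M_j\to\mathrm{Id},\qquad d_j\to h\ \text{ in }C^1_{\mathrm{loc}},\qquad
\int_{-2}^\infty\big(d_j^2+(\del_xd_j)^2\big)(x,0)\,dx\to0 ,
\end{equation}
where $h$ is harmonic and $h_y(0)\ne0$. This is enough. Inequality
\eqref{surgery} is homogeneous in $(d,\psi)$, so it holds for $d_j$. Passing tothe limit and integrating by parts, we get
\[
-2\int\psi(x,0)\,h_y(x,0)\,dx\le2\int|\nabla\psi|^2 .
\]
Choose $\psi$ so that the left side is positive. The inequality then fails for
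small positive multiples of $\psi$.

\smallskip
\noindent\textbf{Case 2. Some Taylor coefficient of $d$ in $r^{1/k}$ is not
identically zero on $(0,\pi)$.}
Let $r^\mu\Theta(\theta)$ be the first nonzero term. Then $\mu>1$, and by
\eqref{deq} this term is harmonic. Hence $\Theta''+\mu^2\Theta=0$, and $\Theta$
has a simple zero $\theta_*\in(0,\pi)$. Take $y_0$ small, let $r_j\to0$, and
set
\[
d_j(v)=r_j^{-\mu}\,d\big(r_je^{i\theta_*}e^{-v}\big).
\]
Then $d_j=Ce^{-\mu x}\sin\mu y+O(r_j^{1/k}e^{-\mu x})$ with $C\neq0$, and the
first derivatives of the error obey the same bound. This gives \eqref{goal}.

\smallskip
\noindent\textbf{Case 3. $d$ is flat at $0$, but $d\not\equiv0$.}
Use the coordinate $\zeta=-z^{-2}$. It maps the sector $|\theta-\pi/2|<\pi/4$
onto the right half-plane and sends $0$ to $\infty$. For large $x_0$, the
function $d$ is defined on $\{\Re\zeta\geq x_0\}$ and decays faster than every
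power of $|\zeta|$. So for each integer $j\ge2$ the function
$|d(\zeta)|(\Re\zeta)^j$ attains its maximum on this half-plane at some point
$\zeta_j$. Let $x_j=\Re\zeta_j$. For every $\zeta$ in the half-plane,
\[
x_j\geq\big(|d(\zeta)|/\sup|d|\big)^{1/j}\,\Re\zeta .
\]
By analyticity, $d$ is nonzero at points with arbitrarily large real part.
Hence $x_j\to\infty$.

For large $j$ define $d_j(v)=d(\zeta_j+x_jv/j)/d(\zeta_j)$ on $\{x\ge-j/2\}$.
By the choice of $\zeta_j$,
\begin{equation}\label{WV}
d_j(0)=1,\qquad |d_j(v)|\le(1+x/j)^{-j}.
\end{equation}
On this half-plane, $|z'(v)/z(v)|+|z''(v)/z'(v)|\le C/j$. So by \eqref{deq},
the coefficients $M_j$ tend to $\mathrm{Id}$ uniformly, together with their
first derivatives. Interior estimates show that a subsequence of $d_j$
converges in $C^1_{\mathrm{loc}}(\C)$ to an entire harmonic function $h$ with
$h(0)=1$ and $|h|\le e^{-x}$. With \eqref{WV}, they also give
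\begin{equation}\label{dominate}
|d_j|+|\nabla d_j|\le C(3+x)^{-2}\qquad\text{for }x\geq-2 .
\end{equation}

The entire function $e^v(h_x-ih_y)$ is bounded, hence constant. Since $h\to0$
as $x\to+\infty$, we have $h=\Re(Ce^{-v})$ for a complex constant $C$, with
$|C|\le1$ and $\Re C=1$. Thus $h=e^{-x}\cos y$. After translating $v$ by
$i\pi/2$, the limit becomes $-e^{-x}\sin y$, which vanishes on the real axis.
By \eqref{dominate} and dominated convergence, \eqref{goal} holds with $y_0=1$.

\smallskip
All three cases are impossible, so $X$ has no boundary branch point.
\end{proof}

\begin{thebibliography}{Wh97}

\bibitem[Alt]{Alt} H.~W. Alt, \emph{Verzweigungspunkte von $H$-Fl\"achen I,
II}, Math. Z. \textbf{127} (1972), 333--362; Math. Ann. \textbf{201} (1973),
33--55.

\bibitem[Boh]{Bo} R. B\"ohme, \emph{New results on the classical problem of
Plateau. On the existence of many solutions}, S\'eminaire Bourbaki 1981/82,
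Ast\'erisque \textbf{92--93} (1982), 1--20.

\bibitem[BT]{BT} R. B\"ohme and A.~J. Tromba, \emph{The index theorem for
classical minimal surfaces}, Ann. of Math. \textbf{113} (1981), 447--499.

\bibitem[Cou]{Cou} R. Courant, \emph{Dirichlet's Principle, Conformal Mapping,
and Minimal Surfaces}, Interscience, 1950.

\bibitem[DHS]{DHS} U. Dierkes, S. Hildebrandt and F. Sauvigny, \emph{Minimal
Surfaces}, Grundlehren Math. Wiss. 339, Springer, 2010.

\bibitem[DHT]{DHT} U. Dierkes, S. Hildebrandt and A.~J. Tromba,
\emph{Regularity of Minimal Surfaces}, Grundlehren Math. Wiss. 340, Springer,
2010.

\bibitem[Gu73]{Gu73} R. Gulliver, \emph{Regularity of minimizing surfaces of
prescribed mean curvature}, Ann. of Math. \textbf{97} (1973), 275--305.

\bibitem[Gu91]{Gu91} R. Gulliver, \emph{A minimal surface with an atypical
boundary branch point}, in Differential Geometry, Pitman Monogr. Surveys Pure
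Appl. Math. 52, Longman, 1991, 211--228.

\bibitem[GL]{GL} R. Gulliver and F.~D. Lesley, \emph{On boundary branch points
of minimizing surfaces}, Arch. Rational Mech. Anal. \textbf{52} (1973), 20--25.

\bibitem[HS]{HS} R. Hardt and L. Simon, \emph{Boundary regularity and embedded
solutions for the oriented Plateau problem}, Ann. of Math. \textbf{110} (1979),
439--486.

\bibitem[HHP]{HHP} L. Hauswirth, F. H\'elein and F. Pacard, \emph{On an
overdetermined elliptic problem}, Pacific J. Math. \textbf{250} (2011),
319--334.

\bibitem[Hay]{Hay} W.~K. Hayman, \emph{The local growth of power series: a
survey of the Wiman--Valiron method}, Canad. Math. Bull. \textbf{17} (1974),
317--358.

\bibitem[Hil]{Hil} S. Hildebrandt, \emph{Boundary behavior of minimal
surfaces}, Arch. Rational Mech. Anal. \textbf{35} (1969), 47--82.

\bibitem[JK]{JK} D. Jerison and N. Kamburov, \emph{Structure of one-phase free
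boundaries in the plane}, Int. Math. Res. Not. IMRN (2016), 5922--5987;
arXiv:1412.4106.

\bibitem[Mo76]{Mo76} F. Morgan, \emph{A smooth curve in $\R^4$ bounding a
continuum of area minimizing surfaces}, Duke Math. J. \textbf{43} (1976),
867--870.

\bibitem[Mo81]{Mo81} F. Morgan, \emph{A smooth curve in $\R^3$ bounding a
continuum of minimal manifolds}, Arch. Rational Mech. Anal. \textbf{75} (1981),
193--197.

\bibitem[Ni69]{Ni69} J.~C.~C. Nitsche, \emph{The boundary behavior of minimal
surfaces. Kellogg's theorem and branch points on the boundary}, Invent. Math.
\textbf{8} (1969), 313--333.

\bibitem[Ni73]{Ni73} J.~C.~C. Nitsche, \emph{A new uniqueness theorem for
minimal surfaces}, Arch. Rational Mech. Anal. \textbf{52} (1973), 319--329.

\bibitem[Ni89]{Ni89} J.~C.~C. Nitsche, \emph{Lectures on Minimal Surfaces},
Vol.~1, Cambridge University Press, 1989.

\bibitem[Oss]{Os} R. Osserman, \emph{A proof of the regularity everywhere of
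the classical solution to Plateau's problem}, Ann. of Math. \textbf{91} (1970),
550--569.

\bibitem[Tom]{To} F. Tomi, \emph{On the local uniqueness of the problem of
least area}, Arch. Rational Mech. Anal. \textbf{52} (1973), 312--318.

\bibitem[Tra]{Tra} M. Traizet, \emph{Classification of the solutions to an
overdetermined elliptic problem in the plane}, Geom. Funct. Anal. \textbf{24}
(2014), 690--720.

\bibitem[Tro]{Tro} A.~J. Tromba, \emph{A Theory of Branched Minimal Surfaces},
Springer, 2012.

\bibitem[Wh94]{Wh94} B. White, \emph{The bridge principle for stable minimal
surfaces}, Calc. Var. Partial Differential Equations \textbf{2} (1994),
405--425.

\bibitem[Wh96]{Wh96} B. White, \emph{Half of Enneper's surface minimizes area},
in Geometric Analysis and the Calculus of Variations, International Press,
1996, 361--367.

\bibitem[Wh97]{Wh97} B. White, \emph{Classical area minimizing surfaces with
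real-analytic boundaries}, Acta Math. \textbf{179} (1997), 295--305.

\bibitem[Wie]{Wie} D. Wienholtz, \emph{A method to exclude branch points of
minimal surfaces}, Calc. Var. Partial Differential Equations \textbf{7} (1998),
219--247.

\bibitem[Yau]{Yau} S.-T. Yau, \emph{Problem section}, in Seminar on
Differential Geometry, Ann. of Math. Stud. 102, Princeton University Press,
1982, 669--706.

\end{thebibliography}

\end{document}
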